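\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\Lm{\Lambda}
\def\Om{\Omega}
\def\lm{\lambda}
\def\ga{\gamma}
\def\ep{\epsilon}
\def\Nn{{\cal N}}
\def\Pp{{\cal P}}
\def\Ll{{\cal L}}
\def\dd{{\rm d}}
\def\rank{{\rm rank}\,}
\def\tr{{\rm tr}\,}
\def\hb{\hfill\vrule height0.18cm width0.14cm\medskip}

\title{Growth of the number of closed geodesics on reversible Finsler manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it In this paper, we prove that on a closed reversible Finsler manifold of dimension at least three with finite fundamental group, the reciprocals of the lengths of the prime closed geodesics have a divergent sum. In particular, the number of prime closed geodesics of length at most $t$ exceeds $t/(\log t)^{1+\ep}$ for arbitrarily large $t$. We also bound this number from below by a positive multiple of $\log t$ for all large $t$. No curvature or non-degeneracy condition is imposed.}
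\end{abstract}

{\bf Key words}: Closed geodesic, growth rate, reversible Finsler metric, Smith theory, spheres.

{\bf 2020 Mathematics Subject Classification}: 53C22, 58E05, 58E10, 55P35.

\section{Introduction and main results}

Throughout, $(M,F)$ is a closed connected Finsler manifold of dimension $n$. For a loop $c:S^1=\R/\Z\to M$ we write $L(c)$ for its length and put $c^m(s)=c(ms)$ for $m\in\Z$. A non-constant closed geodesic is {\it prime} when it is not of the form $c^m$ with $m\ge2$. The metric is {\it reversible} when $F(-X)=F(X)$ for all $X\in TM$, as is the case for Riemannian metrics. Let $\Pp$ contain exactly one prime closed geodesic for each image of a closed geodesic, and put
$$\Nn(t)=\#\{c\in\Pp\mid L(c)\le t\}.$$
The closed geodesic problem asks whether $\Nn(t)$ is unbounded and, if it is, how fast it grows.

Katok in \cite{Kat} constructed irreversible metrics on spheres for which $\Pp$ is finite. For irreversible metrics on $S^n$ one therefore looks for the finite lower bound conjectured by Anosov in \cite{Ano}. Without assuming that all closed geodesics are non-degenerate, i.e., that the metric is {\it bumpy}, this has been studied under curvature pinching by Duan and Xie in \cite{DX1} and \cite{DX2}, and by Dong and Duan in \cite{DD}.

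For Riemannian metrics one expects $\Pp$ to be infinite whenever $n\ge2$. By Gromoll and Meyer \cite{GM} and Vigu\'e-Poirrier and Sullivan \cite{VS}, this holds if $M$ is simply connected and $H^*(M;\Q)$ needs at least two generators. Bangert \cite{Ban} and Franks \cite{Fra} settled the case of $S^2$. Very recently, the preprint \cite{Op} obtained infinitely many closed geodesics on every Riemannian sphere, and Chen, Deng and Zhang in \cite{CDZ} treated the simply connected compact rank one symmetric spaces.

Less is known about growth. Hingston in \cite{Hin} proved that on every Riemannian $S^2$ the function $\Nn(t)$ grows at least like the counting function of the prime numbers, and Albach in \cite{Alb} raised the exponent to two for reversible Finsler $2$-spheres. The prime number rate is also known for certain infinite fundamental groups (cf. \cite{BH} and \cite{RT}). On simply connected manifolds, the estimates of Gromov \cite{Gro} and of Ballmann and Ziller \cite{BZ} require a bumpy metric, and on spheres they yield only a constant. We know of no earlier growth estimate valid for all Riemannian metrics on any simply connected closed manifold of dimension $n\ge3$.

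In this paper we obtain such an estimate on all of them.

\medskip

{\bf Theorem 1.1.} {\it Let $(M,F)$ be a closed Finsler manifold of dimension $n\ge3$ with finite fundamental group. Suppose that $F$ is reversible, or that the rational cohomology algebra of the universal cover of $M$ needs at least two generators. Then}
\begin{equation}\label{main}
\sum_{c\in\Pp}\frac1{L(c)}=+\infty\qquad\mbox{\it and}\qquad \liminf_{t\to\infty}\frac{\Nn(t)}{\log t}>0.
\end{equation}

By partial summation, the first assertion gives
\begin{equation}\label{rate}
\limsup_{t\to\infty}\ \Nn(t)\,\frac{\log t\,(\log\log t)^2}{t}=+\infty.
\end{equation}
The main case of Theorem 1.1 is deduced from the following property of the length spectrum.

\medskip

{\bf Theorem 1.2.} {\it Let $M$ be closed and simply connected of dimension $n\ge3$, with $H^*(M;\Q)$ generated by one element. Let $F$ be reversible with $\Nn(t)<\infty$ for all $t$. Then there are a prime number $p$ and a constant $W>0$ with the following property. For every $J>0$ there is an interval $I=(\alpha,\beta)$, $0<\alpha<\beta<\infty$, such that for all large $a\in\N$, each closed subinterval of $p^aI$ of length $W$ contains a multiple of $L(c)$ for some $c\in\Pp$ with $L(c)>J$.}

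\medskip

First, we show that a cycle of loops which bounds can be filled after increasing the length by a constant independent of its degree (cf. Proposition 3.3 below). Second, we attach to each level $t$ an integer $b(t)$, a corrected total Betti number of the sublevel set, and prove $b(pt)\ge b(t)$ by Smith theory (cf. Lemma 4.1). At a critical level we include only one of the two orientations of each closed geodesic. Reversibility then shows that in a long interval which meets only iterates of short geodesics, $b$ is bounded and exceeds its minimum on some subinterval (cf. Lemma 4.3). Together these facts give Theorem 1.2. Finally, an argument with Riesz products turns Theorem 1.2 into (\ref{main}).

\medskip

{\bf Remark 1.3.} (i) Katok's examples show that reversibility cannot be dropped on spheres. For reversible metrics on $S^2$, (\ref{main}) follows from \cite{Alb}. Combined with \cite{RT}, Theorem 1.1 gives (\ref{main}) on every closed Riemannian $3$-manifold.

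(ii) The idea of playing the Smith inequality against a uniform filling bound is due to Shelukhin \cite{She1}. \c{C}ineli, Ginzburg and G\"urel used it for Reeb flows in \cite{CGG}. Part (i) of Proposition 3.3 is, for spheres, the resonance theorem of Hingston and Rademacher \cite{HR}. The operation in Lemma 3.1 is a version of the loop coproduct of Sullivan and of Goresky and Hingston \cite{GH}, and related uniform bounds in Floer theory are proved in \cite{She2}. Lemma 2.3 follows the argument of \cite{VS}. Equivariant cohomology of the loop space is also a tool of \cite{CDZ}. We use no result of \cite{Op} or \cite{CDZ}, and claim no priority for intermediate statements which may also occur there.

(iii) The rate (\ref{rate}) is attained along a sequence. We do not obtain the bound ${\rm const}\cdot t/\log t$ for all large $t$, which \cite{Hin} gives on $S^2$. Anosov's conjecture for irreversible metrics is not addressed here.

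\medskip

We write $\F=\F_p$ for the field with $p$ elements, and use singular homology. The letter $C$ denotes positive constants which may change from line to line, and which never depend on levels, degrees or chains.

\section{Morse theory and homology of the free loop space}

\subsection{Morse theory for closed geodesics}

Let $\Lm$ be the Hilbert manifold of $H^1$ loops in $M$, with the energy $E(\ga)=\frac12\int_0^1F(\dot\ga)^2ds$, the $S^1$-action by time shift, and the involution $\tau\ga=\ga^{-1}$. For $t>0$ put
$$\Lm^t=\{\ga\in\Lm\mid 2E(\ga)<t^2\},$$
and let $K_t$ be the set of closed geodesics of length $t$. We call $t$ {\it critical} if $K_t\neq\emptyset$, and {\it regular} otherwise. Since (\ref{main}) is trivial when some $\Nn(t)$ is infinite, we make the following assumption.

\medskip

{\bf (FCG)} {\it $\Nn(t)<\infty$ for every $t>0$.}

\medskip

For $c\in K_t$ put $C_*(c)=H_*(\Lm^t\cup S^1\cdot c,\Lm^t)$. Let $\hat i(c)=\lim_{m\to\infty} i(c^m)/m$ be the mean index, where $i$ is the Morse index.

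\medskip

{\bf Lemma 2.1.} (cf. \cite{GM}, \cite{Mat}, \cite{Rad} and \cite{BL}) {\it Assume (FCG), and take coefficients in any field.

(i) If $0<t<s$ and $(t,s)$ contains no critical value, then $\Lm^t\cup K_t\subset\Lm^s$ induces an isomorphism in homology. For small $t$, $\Lm^t$ is homotopy equivalent to $M$.

(ii) $H_*(\Lm^t\cup K_t,\Lm^t)$ is the direct sum of the $C_*(c)$ over the $S^1$-orbits in $K_t$.

(iii) For each prime closed geodesic $c$ we have $\sup_{m\ge1}\dim C_*(c^m)<\infty$, and $C_j(c^m)=0$ if $|j-m\hat i(c)|>3n$.}

\medskip

{\bf Lemma 2.2.} (cf. \cite{Gro}) {\it If $M$ is simply connected, there is $\kappa>0$ such that $H_j(\Lm^{\kappa j};\Q)\to H_j(\Lm;\Q)$ is onto for every $j\ge1$.}

\subsection{Homology of the free loop space}

Let $M$ be simply connected, with minimal model $(\wedge V,\dd)$. By \cite{VS}, $H^*(\Lm;\Q)$ is the cohomology of $\Ll=\wedge(V\oplus\bar V)$. Here $\dd\bar x=-s(\dd x)$, where $s$ is the derivation of degree $-1$ with $sx=\bar x$ and $s\bar x=0$ for $x\in V$. Up to sign, $s$ induces the operator $\Delta$ of degree $-1$ defined by the $S^1$-action.

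\medskip

{\bf Lemma 2.3.} {\it If $H^*(M;\Q)$ needs at least two generators, there is $W_1\in\N$ such that $\max_{j\le i\le j+W_1}\dim H_i(\Lm;\Q)\to\infty$ as $j\to\infty$.}

\medskip

{\bf Proof.} By \cite{VS}, $V$ has at least two generators of odd degree. Order the generators by degree. Let $y_1,y_2$ be the first two odd ones, and $x_1,\dots,x_r$ the even ones preceding $y_2$. Then $\dd y_1$ and $\dd y_2$ are polynomials in the $x_i$, and $\dd x_i=y_1P_i(x_1,\dots,x_{i-1})$ with $P_i(0)=0$. Hence the quotients $\Ll_i=\Ll/(x_1,\dots,x_i)$ are complexes, and there are exact sequences
$$0\to\Ll_{i-1}\stackrel{x_i}{\longrightarrow}\Ll_{i-1}\to\Ll_i\to0.$$
They give $\dim H^j(\Ll_r)\le2^r\max_{j-C\le i\le j}\dim H^i(\Ll)$.

In $\Ll_r$ we have $\dd\bar x_i\in(\bar x_1,\dots,\bar x_{i-1})$ and $\dd\bar y_1,\dd\bar y_2\in(\bar x_1,\dots,\bar x_r)$. So the elements $\bar x_1\cdots\bar x_r\bar y_1^{k_1}\bar y_2^{k_2}$ are cocycles. Their classes are independent, as one sees by projecting to $(\wedge\bar V,0)$. At least $k+1$ of them have degree $\sum_i|\bar x_i|+k|\bar y_1||\bar y_2|$, which proves the lemma. \hb

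From now until the end of Section 4.2 we make the following assumption.

\medskip

{\bf (ONE)} {\it $F$ is reversible, $M$ is simply connected, $n\ge3$, and $H^*(M;\Q)=\Q[x]/(x^{h+1})$ with $|x|=d$, where $h=1$ if $d$ is odd.}

\medskip

If $d$ is odd, put $Q=M$ and $D=d-1$. If $d$ is even, put $D=d(h+1)-2$, and let $Q\to M$ be the unit sphere bundle of an oriented vector bundle of rank $d$ whose Euler class is rationally non-zero. Such a bundle exists, because on a finite complex every integral class of even degree $d$ has a non-zero multiple which is the Euler class of a rank $d$ bundle (cf. \cite{GSW}). For $d=2$ we take the Euler class to be a generator of $H^2(M;\Z)$.

In all cases $D$ is even, and $Q$ is a simply connected rational homology sphere of dimension $D+1$. So there is a smooth map $f:S^{D+1}\to Q$ of non-zero degree. If $n=3$, we take $f$ to be a homotopy equivalence and put $p=2$. If $n\ge4$, we fix a prime $p>h+1$ so large that $f$ is an isomorphism in $\F$-homology and $H^*(M;\F)=\F[x]/(x^{h+1})$. Coefficients now lie in $\F$ unless indicated. Let $H_\ep$ and $H^\ep$ denote the sums of the groups $H_j$ and $H^j$ with $j\equiv d-1\pmod2$.

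\medskip

{\bf Lemma 2.4.} {\it (i) $\dim H_j(\Lm)\le1$ for all $j$, and $\dim H_j(\Lm)=\dim H_{j+1}(\Lm)$ if $j>0$ and $j\equiv d-1\pmod2$.

(ii) The restriction $H^\ep_{S^1}(\Lm)\to H^\ep(\Lm)$ from Borel cohomology is onto.

(iii) If $n\ge4$ and $j=d+kD$ with $k\ge0$, then the traces of $\tau$ on $H_j(\Lm)$ and on $H_{j+1}(\Lm)$ are different.}

\medskip

{\bf Proof.} If $d$ is odd, $H^*(\Lm;\Q)$ has the basis $\bar x^k$, $x\bar x^k$, $k\ge0$, and $s(x\bar x^k)=\bar x^{k+1}$. If $d$ is even, $V$ has a basis $x,y$ with $\dd y=x^{h+1}$. Then the reduced cohomology of $\Ll$ has the basis
$$\alpha_{i,k}=x^i\bar x\bar y^k,\qquad \beta_{i,k}=x^{i+1}\bar y^k+k(h+1)x^iy\bar x\bar y^{k-1},\qquad 0\le i<h,\ k\ge0.$$
Here $|\beta_{i,k}|=(i+1)d+kD$ and $s\beta_{i,k}=(i+1+k(h+1))\alpha_{i,k}$.

The Eilenberg--Moore spectral sequence bounds $H^*(\Lm;\F)$ by the Hochschild homology of $\F[x]/(x^{h+1})$. When $d$ is odd or $p\nmid h+1$, the latter has the same graded dimension as the rational cohomology just listed. Hence $H^*(\Lm;\Z_{(p)})$ is torsion free, and (i) follows.

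Consider the Serre spectral sequence with coefficients $\Z_{(p)}$ of the Borel construction of $\Lm$ relative to a constant loop. Let $u$ generate $H^2(BS^1)$. The differential $d_2=\pm u\Delta$ is injective in total degrees congruent to $d$ modulo $2$, and zero in the others. So $E_3$ lies in a single parity and the sequence degenerates there. Reduction modulo $p$ gives (ii).

In (iii), $H^j(\Lm;\Q)$ is a line, so the first trace is $\pm1$. If $d>2$, then $H^{j+1}(\Lm;\Q)=0$. If $d=2$, then $h\ge2$, and $H^{j+1}(\Lm;\Q)$ is spanned by $\alpha_{1,k}=\bar x\beta_{0,k}$. Since $\tau^*\bar x=-\bar x$, the two traces are then opposite. They remain different modulo the odd prime $p$. \hb

\section{Some filling estimates for loop spaces}

In this section paths are $H^1$ Moore paths, so that concatenation is associative, and $\bar\eta$ is the path $\eta$ reversed. A {\it filtered space} is a space $X$ with a continuous function $\ell\ge0$, and $X^t=\{\ell<t\}$. A {\it bounded equivalence} is a homotopy equivalence for which the two maps and the two homotopies increase $\ell$ by at most a constant. Path spaces are filtered by length, and products of path spaces by the sum of the lengths.

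If $Q\ne M$, choose a metric connection on $\pi:Q\to M$, and measure lengths in $Q$ by the continuous norm $F(\pi_*\xi)+|\xi^{\rm vert}|$.

\subsection{Based loops on $Q$}

Cover $S^{D+1}$ by two open discs $U_\pm$ meeting in a collar of the equator $S^D$. Fix $s_0\in S^D$, and let $\Om$ be the space of loops in $Q$ based at $o=f(s_0)$. Contractions of $U_\pm$ to $s_0$ give paths $\zeta_s^\pm$ of bounded length from $o$ to $f(s)$, for $s\in U_\pm$, which are constant for $s=s_0$. Put $g(s)=\zeta_s^-\bar\zeta_s^+\in\Om$ for $s\in S^D$.

Let $A$ be the algebra of singular chains on $\Om$, and let $v\in A_D$ be a cycle representing $g_*[S^D]$. By the choice of $p$, the homotopy fibre
$$\Phi=\{(s,\eta)\mid s\in S^{D+1},\ \eta\mbox{ is a path from }o\mbox{ to }f(s)\}$$
is $\F$-acyclic, and $H_*(\Om)=H_*(\Om S^{D+1})=\F[v]$. Approximation by broken geodesics of an auxiliary Riemannian metric gives the following property.

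\medskip

{\bf (Fin)} {\it For $X=\Om$ or $\Phi$ and every $R$, the map $H_*(X^R)\to H_*(X^{R'})$ has finite rank for large $R'$. Consequently the whole kernel of $H_*(X^R)\to H_*(X)$ dies in some $X^{R'}$.}

\medskip

For a singular simplex $\sigma$ in $\Om$, let $\ell(\sigma)$ be the maximal length of its loops. For a tensor product of simplices take the sum of these numbers. For an element of $A^{\otimes k}$ take the maximum over the terms which occur. Then $\ell(aa')\le\ell(a)+\ell(a')$.

The set $(\Om\times\Om)^t$ is the union of the open sets $\Om^r\times\Om^{t-r}$. So the theorem on small chains and the naturality of the Eilenberg--Zilber equivalence identify its homology with that of $\{a\in A\otimes A\mid\ell(a)<t\}$. Define a chain map $\delta$ of $A\otimes A$ by
$$\delta(a\otimes a')=av\otimes a'-a\otimes va'.$$

{\bf Lemma 3.1.} {\it For each cycle $z\in A_j$ there are a cycle $\lm(z)\in(A\otimes A)_{j-D}$ and a chain $\mu(z)\in(A\otimes A)_{j+1}$, both satisfying $\ell\le\ell(z)+C$, such that}
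\begin{equation}\label{cut}
z\otimes1-1\otimes z=\delta\lm(z)+\partial\mu(z).
\end{equation}

{\bf Proof.} Let $X$ be the space of pairs $(\alpha,\beta)$, where $\alpha$ runs from $o$ to a point $q\in Q$ and $\beta$ runs from $q$ to $o$. It projects to $Q$ by $(\alpha,\beta)\mapsto q$, with fibre $\Om\times\Om$ over $o$. Let $Y=f^*X$ be its pull-back to $S^{D+1}$. Put $t=\ell(z)+1$, and let $\xi\in H_j((\Om\times\Om)^t)$ be the class of $z\otimes1-1\otimes z$. Sliding $q$ along the loops of $z$ shows that $\xi$ vanishes in $X^t$.

\medskip

{\bf Claim:} {\it $\xi$ vanishes in $Y^{t+C}$.}

\medskip

Let $X_R^t$ consist of the tuples $(\alpha,\beta,s,\eta)$, where $(\alpha,\beta)\in X^t$, $s\in S^{D+1}$, and $\eta$ is a path of length less than $R$ from $q$ to $f(s)$. For an open set $U\subset Q$, let ${\cal G}_R^t(U)$ be the relative homology of the projection $X_R^t|_U\to X^t|_U$. Call $U$ {\it good} if for each $R$ there is $R'$ such that ${\cal G}_R^t(U)\to{\cal G}_{R'}^t(U)$ is zero for all $t$.

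Suppose that the points of $U$ are joined to $o$ by a continuous family of paths of length at most $C$. Concatenate $\eta$ with these paths. For $R''\ge R+C$, this shows that the inclusion $X_R^t|_U\subset X_{R''+C}^t|_U$ factors, up to a homotopy over $X^t|_U$, through
$$X^t|_U\times\Phi^{R+C}\longrightarrow X^t|_U\times\Phi^{R''}.$$
By (Fin), $\Phi^{R+C}\to\Phi^{R''}$ is zero in reduced homology for large $R''$. So $U$ is good by the K\"unneth formula. By the Mayer--Vietoris sequence, $U\cup U'$ is good if $U$, $U'$ and $U\cap U'$ are: a first increase of $R$ kills the image of a class in the group of $U\cap U'$, and a second one kills its preimage in the groups of $U$ and $U'$. Induction over a finite cover shows that $Q$ is good.

Embed $Y^t$ in $X_1^t$ by taking $\eta$ constant. Since $\xi$ vanishes in $X^t$, it is the boundary of a class in ${\cal G}_1^t(Q)$. Hence it vanishes in $X_R^t$, with $R$ independent of $z$. The map $X_R^t\to Y^{t+2R}$, $(\alpha,\beta,s,\eta)\mapsto(s,\alpha\eta,\bar\eta\beta)$, restricts to the inclusion on $Y^t$. This proves the claim.

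\medskip

The paths $\zeta_s^\pm$ give bounded equivalences $Y|_{U_\pm}\simeq\Om\times\Om$ and $Y|_{U_+\cap U_-}\simeq S^D\times\Om\times\Om$. Under them, the inclusion of $Y|_{U_+\cap U_-}$ into $Y|_{U_-}$ becomes the projection, and its inclusion into $Y|_{U_+}$ becomes
$$\theta(s,\alpha,\beta)=(\alpha\, g(s),\overline{g(s)}\,\beta).$$
The following equalities hold after increasing the level by a constant. By the claim and the Mayer--Vietoris sequence, $(\xi,0)$ is the image of a class $1\times\xi_0+[S^D]\times\lm$. The second component gives $\xi_0=0$, and then the first gives $\xi=\theta_*([S^D]\times\lm)$. We have $(g,\bar g)_*[S^D]=v\otimes1-1\otimes v$ in a fixed sublevel set of $\Om\times\Om$. Thus $\xi=\delta\lm$ in $(\Om\times\Om)^{t+C}$, which is (\ref{cut}). \hb

For $m\ge0$ let $l_m$ be the infimum of $\ell$ over the cycles representing $v^m$.

\medskip

{\bf Lemma 3.2.} {\it (i) There is $\rho>0$ such that $|\rho\, l_m-mD|\le C$ for all $m$.

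(ii) Every boundary $z\in A$ bounds a chain with $\ell\le\ell(z)+C$.}

\medskip

{\bf Proof.} Choose a cocycle $\omega_m$ of degree $mD$ with $\omega_m(v^m)=1$ which vanishes on the chains in $\Om^{l_m}$. Extend it by zero to the other degrees. The map $\delta$ is injective on $\F[v]\otimes\F[v]$. So, if a cycle $w$ represents $v^{m+1}$, then (\ref{cut}) gives
\begin{equation}\label{cop}
[\lm(w)]=\sum_{i+k=m}v^i\otimes v^k.
\end{equation}

(i) Evaluating $\omega_i\otimes\omega_k$ on (\ref{cop}) yields $l_i+l_k\le l_{i+k+1}+C$. Concatenation yields $l_{i+k}\le l_i+l_k$. Therefore $|l_{i+k}-l_i-l_k|\le C$, and $l_m$ differs from a linear function of $m$ by a bounded amount. The slope is positive because $l_m\to\infty$ by (Fin).

(ii) Let $z$ have degree $j$, and define $m$ by $mD\le j<(m+1)D$. Choose a cycle $w$ representing $v^{m+1}$ with $\ell(w)\le l_m+C$. Define a chain map $\Psi:A^{\otimes4}\to A$, with the Koszul sign, by
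$$\Psi(a_1\otimes a_2\otimes a_3\otimes a_4)=\pm\,\omega_m(a_1a_4)\,a_3a_2.$$
It lowers $\ell$ by at least $l_m$. Since $v$ has even degree, direct substitution gives
$$\Psi(\delta y\otimes y')=-\Psi(y\otimes\delta y'),\qquad y,y'\in A\otimes A.$$
Take $y=\lm(z)$ and $y'=\lm(w)$, and apply (\ref{cut}) to $z$ and to $w$. We find that
\begin{equation}\label{four}
\Psi\big((z\otimes1-1\otimes z)\otimes\lm(w)\big)+\Psi\big(\lm(z)\otimes(w\otimes1-1\otimes w)\big)
\end{equation}
is the boundary of $\Psi\big(\mu(z)\otimes\lm(w)\pm\lm(z)\otimes\mu(w)\big)$. This chain satisfies
$$\ell\le\ell(z)+\ell(w)-l_m+C\le\ell(z)+C.$$

Write $\lm(z)=\sum z'\otimes z''$ and $\lm(w)=\sum w'\otimes w''$. We have $\omega_m(z')=0$ because $|z'|\le j-D<mD$, and $\omega_m(z'w)=0$ because $|w|>mD$. So the second term of (\ref{four}) is zero.

Next, $\omega_m(zw'')=0$. This is clear unless $|w''|=0$, and in that case $zw''$ is a boundary. Thus (\ref{four}) equals $-ez$, where
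$$e=\sum\omega_m(w'')\,w'\in A_0.$$
We have $\ell(e)\le C$, and $[e]=1$ by (\ref{cop}). By (Fin), $e-1$ bounds a chain with $\ell\le C$. Hence both $ez$ and $ez-z$ bound chains with $\ell\le\ell(z)+C$. \hb

\subsection{Free loops on $M$}

{\bf Proposition 3.3.} {\it There is $C_0>0$ such that for all $t>0$ and all $j$:

(i) the map $H_j(\Lm^t)\to H_j(\Lm)$ is zero if $j\ge\rho t+C_0$, and onto if $j\le\rho t-C_0$;

(ii) its kernel is mapped to zero in $H_j(\Lm^{t+C_0})$.}

\medskip

{\bf Proof.} Call a filtered space $X$ {\it tame} if, for some $C$ and all $t$,
\begin{align}
H_j(X^t)&\to H_j(X^{t+C})&&\mbox{is zero for }j\ge\rho t+C,\label{t1}\\
H_j(X,X^t)&\to H_j(X,X^{t+C})&&\mbox{is zero for }j\le\rho t-C.\label{t2}
\end{align}
Tameness is invariant under bounded equivalences. By Lemma 3.2, $\Om$ is tame. Indeed, in the range (\ref{t1}) all classes die in $\Om$. In the range (\ref{t2}) the group $H_j(\Om,\Om^t)$ is the kernel of $H_{j-1}(\Om^t)\to H_{j-1}(\Om)$.

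The two-step Mayer--Vietoris argument of Lemma 3.1 shows that a union of two tame open sets with tame intersection is tame. Suppose that $X$ maps to a closed manifold, and that the preimages of all small convex open sets are tame. Induction over a finite cover by convex balls then shows that $X$ is tame.

We apply this twice. Suppose first that $Q\neq M$. Let $P$ be the space of paths in $Q$ from $o$ to the fibre $S^{d-1}$ through $o$. Under the end point map $P\to S^{d-1}$, preimages of convex sets are boundedly equivalent to $\Om$. So $P$ is tame. Projection and horizontal lift form a bounded equivalence $P\simeq\Om M$; the homotopy on $P$ follows a path for part of the time and continues horizontally. Thus $\Om M$ is tame in all cases.

Using the map $\ga\mapsto\ga(0)$, we conclude in the same way that $\Lm$, filtered by length, is tame. The inclusion $\Lm^t\subset\{L<t\}$ is a weak homotopy equivalence, by the usual deformation to broken geodesics of almost constant speed. So (\ref{t1}) and (\ref{t2}) hold for the sets $\Lm^t$.

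This gives (i), and also (ii) for $j\ge\rho t+C$. For smaller $j$, put $t'=t+(2C+1)/\rho$. The image in $\Lm^{t'}$ of a class in the kernel is the boundary of a class in $H_{j+1}(\Lm,\Lm^{t'})$. The latter dies at the level $t'+C$ by (\ref{t2}). \hb

\section{The length spectrum and proofs of the main results}

\subsection{A Smith type inequality}

We assume (FCG) and (ONE). A closed geodesic is never a time shift of its inverse, since its velocity would then vanish somewhere. Hence $K_t$ is the disjoint union of $K_t^+$ and $\tau K_t^+$, where $K_t^+$ consists of the time shifts of the $c^m$ with $c\in\Pp$, $m\ge1$ and $mL(c)=t$. Put
$$X_t=\Lm^t\cup K_t^+.$$
The homeomorphism $\ga\mapsto\ga^p$ from $\Lm$ onto the fixed set of $\Z_p\subset S^1$ carries $X_t$ onto the fixed set of $X_{pt}$.

For $X\subset\Lm$ with finite dimensional homology, let $\phi_X:H_*(X)\to H_\ep(\Lm)$ be induced by inclusion followed by projection. Define
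$$b(X)=\dim H_*(X)-2\,\rank\phi_X,\qquad b(t)=b(X_t).$$
By Lemma 2.1, the function $b$ is constant on each interval of regular values. Its one-sided limits are $b(t-)=b(\Lm^t)$ and $b(t+)=b(\Lm^t\cup K_t)$.

\medskip

{\bf Lemma 4.1.} {\it For every $t>0$ we have $b(pt)\ge b(t)$.}

\medskip

{\bf Proof.} Put $X=X_{pt}$. We first check that
\begin{equation}\label{loc}
H^*_{\Z_p}(X)[u^{-1}]\longrightarrow H^*_{\Z_p}(X^{\Z_p})[u^{-1}]\quad\mbox{is an isomorphism.}
\end{equation}
Each $\Lm^s$ deforms $\Z_p$-equivariantly onto a finite dimensional manifold of broken geodesics. So (\ref{loc}) holds for $\Lm^s$ by the localization theorem (cf. \cite{AP}). It holds for $\Lm^{pt}\cup K_{pt}$ by Lemma 2.1 (i), applied to this space and to its fixed set. Hence it holds for the pair $(\Lm^{pt}\cup K_{pt},\Lm^{pt})$. By excision, the restriction map of this pair is the direct sum of those of $(X,\Lm^{pt})$ and $(\tau X,\Lm^{pt})$. Now (\ref{loc}) follows from the five lemma.

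The circle bundle $B\Z_p\to BS^1$ has Euler class $pu=0$. So, for any $S^1$-space or pair, the Gysin sequence gives an exact sequence of $\F[u]$-modules
\begin{equation}\label{gys}
0\to H^*_{S^1}\to H^*_{\Z_p}\to H^{*-1}_{S^1}\to0.
\end{equation}
Applied to $(X,X^{\Z_p})$, it shows that (\ref{loc}) also holds for $H^*_{S^1}$.

Next let $Y$ be an $S^1$-space on which $\Z_p$ acts trivially. Projecting $H^*(B\Z_p)$ to its even part gives a natural $\F[u]$-linear map
\begin{equation}\label{triv}
H^*_{S^1}(Y)\to H^*(Y)\otimes H^*(B\Z_p)\to H^*(Y)[u].
\end{equation}
By (\ref{gys}), its source is torsion free. The Gysin sequence of $Y\times ES^1\to Y\times_{S^1}ES^1$ then shows that (\ref{triv}) is an isomorphism modulo $u$. Both sides are free graded modules, so it is an isomorphism.

Put $H=H^*_{S^1}(X)$. The Gysin sequence
$$0\to H/uH\to H^*(X)\to\ker(u:H\to H)\to0$$
shows that $H$ is finitely generated. If $H$ has rank $r$, and its torsion submodule $T$ has $q$ cyclic summands, then $\dim H^*(X)=r+2q$.

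Let $H'\subset H$ be the image of $H^\ep_{S^1}(\Lm)$, and let $r'$ be its rank. Apply localization, and (\ref{triv}) for the inclusion $X^{\Z_p}\subset\Lm^{\Z_p}$. This gives
$$r=\dim H_*(X_t),\qquad r'\le\rank\phi_{X_t}.$$
By Lemma 2.4 (ii), the image of $H'$ in $H/uH$ has dimension $\rank\phi_X$. Its further image in $H/(uH+T)$ has dimension at most $r'$, because the image of $H'$ in $H/T$ is free of rank $r'$. Hence $\rank\phi_X\le r'+q$, and
$$b(pt)\ge r+2q-2(r'+q)=r-2r'\ge b(t).$$
This completes the proof of Lemma 4.1. \hb

For a critical value $t$ put $X_-=\Lm^t$, $X_+=\Lm^t\cup K_t$ and $G=H_*(X_+,X_-)$. Let $Z\subset G$ be the image of $H_*(X_+)$, and let $B\subset Z$ be the image of $\ker\phi_{X_+}$. These are graded modules over the group algebra $\F[\tau]$ of $\{1,\tau\}$, and $G$ is free. By the definitions,
\begin{equation}\label{ZB}
Z/B\cong{\rm im}\,\phi_{X_+}/{\rm im}\,\phi_{X_-},
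\end{equation}
and for each $j$ there is an exact sequence
\begin{equation}\label{les}
0\to G_{j+1}/Z_{j+1}\to H_j(X_-)\to H_j(X_+)\to Z_j\to0.
\end{equation}

{\bf Lemma 4.2.} {\it If $b(t-)+b(t+)\le2b(t)$, then each $B_j$ is a free $\F[\tau]$-module.}

\medskip

{\bf Proof.} By (\ref{ZB}) and (\ref{les}),
$$b(t+)-b(t-)=2\dim B-\dim G.$$
Define $B'\subset G'$ in the same way, with $X_t$ in place of $X_+$. Then $b(t)-b(t-)=2\dim B'-\dim G'$. Moreover $G=G'\oplus\tau G'$ and $B\supset B'\oplus\tau B'$. Therefore
$$b(t-)+b(t+)-2b(t)=2\dim\big(B/(B'\oplus\tau B')\big),$$
and the hypothesis forces $B=B'\oplus\tau B'$. \hb

\subsection{Proof of Theorem 1.2}

Call an interval {\it $J$-free} if it contains no multiple of $L(c)$ for any $c\in\Pp$ with $L(c)>J$. Choose $W_0$ such that
\begin{equation}\label{W}
\rho(W_0-C_0-1)>D+3n+C_0+1,
\end{equation}
and put $W=2W_0+C_0+1$.

\medskip

{\bf Lemma 4.3.} {\it For every $J>0$ there are $s_J$ and $b_J\in\N$ such that each $J$-free interval $[s,s+W]$ with $s\ge s_J$ contains a critical value $t$ satisfying}
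$$b(t-)+b(t+)>2b(t)\qquad\mbox{\it and}\qquad b(t\pm)\le b_J.$$

{\bf Proof.} Choose regular values $s_1\in(s,s+1)$ and $s_2\in(s+2W_0,s+2W_0+1)$.

Let $r\in[s_1,s_2]$ be regular. By Proposition 3.3 (i) and Lemma 2.4 (i), the dimensions of the even and odd parts of the image of $H_*(\Lm^r)\to H_*(\Lm)$ differ by at most $C$. By Proposition 3.3 (ii), the kernel has dimension at most $\dim H_*(\Lm^{r+C_0},\Lm^r)$. Only a bounded number of iterates of the finitely many prime closed geodesics of length at most $J$ contribute to this group. So Lemma 2.1 gives $b(r)\le b_J$, with $b_J$ independent of $s$.

It remains to find $t\in(s_1,s_2)$ satisfying the first inequality. Choose $j=d+kD$ with $|j-\rho(s+W_0)|\le D$. Then $H_{j+1}(\Lm)$ is a summand of $H_\ep(\Lm)$, and $H_j(\Lm)$ is not. By (\ref{W}) and Proposition 3.3 (i), for $i=j,j+1$,
\begin{equation}\label{ends}
H_i(\Lm^{s_1})\to H_i(\Lm)\ \mbox{ is zero,}\qquad H_i(\Lm^{s_2})\to H_i(\Lm)\ \mbox{ is onto.}
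\end{equation}

{\bf Claim:} {\it For large $s$, we have $H_j(\Lm^{s_1})=0$ and $H_j(\Lm^{s_2})\cong H_j(\Lm)$.}

\medskip

Let $c$ be prime, and let $t=mL(c)$ lie in $[s_1,s_1+C_0]\cup[s_2,s_2+C_0]$. Then $L(c)\le J$. If $\hat i(c)=\rho L(c)$, then (\ref{W}) gives
$$|j+1-m\hat i(c)|=|j+1-\rho t|>3n.$$
For the finitely many other $c$ with $L(c)\le J$, the difference $|j+1-m\hat i(c)|$ tends to infinity with $s$. So for large $s$, Lemma 2.1 gives $H_{j+1}(\Lm^{s_i+C_0},\Lm^{s_i})=0$ for $i=1,2$. By Proposition 3.3 (ii), $H_j(\Lm^{s_i})\to H_j(\Lm)$ is injective. The claim now follows from (\ref{ends}).

\medskip

Suppose that $b(t-)+b(t+)\le2b(t)$ at every critical value in $(s_1,s_2)$. At each of these values, $B_{j+1}$ and $Z_j=B_j$ are free, by Lemma 4.2 and (\ref{ZB}). There are two cases.

\medskip

{\bf Case 1:} $n\ge4$.

The trace of $\tau$ on a free module is zero. So (\ref{les}) gives
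$$\tr(\tau|H_j(X_+))-\tr(\tau|H_j(X_-))=\tr(\tau|Z_{j+1}/B_{j+1}).$$
Sum this over the critical values in $(s_1,s_2)$. By the claim, the left side adds up to $\tr(\tau|H_j(\Lm))$. By (\ref{ZB}) and (\ref{ends}), the right side adds up to $\tr(\tau|H_{j+1}(\Lm))$. This contradicts Lemma 2.4 (iii).

\medskip

{\bf Case 2:} $n=3$.

Here $p=2$, $j$ is odd, and $H_{j+1}(\Lm)=\F$. Put $\sigma=1+\tau$, so that $\sigma^2=0$. By (\ref{ZB}) and (\ref{ends}), there is exactly one critical value $t\in(s_1,s_2)$ with $Z_{j+1}\ne B_{j+1}$.

Free submodules of finite $\F[\tau]$-modules are direct summands. So at the critical values in $(s_1,t)$ the outer terms of (\ref{les}) are free. Starting from $H_j(\Lm^{s_1})=0$, we see that $H_j(\Lm^t)$ is free.

At $t$, the line $Z_{j+1}/B_{j+1}$ is a submodule of the free module $G_{j+1}/B_{j+1}$. Hence there is $\xi\in G_{j+1}$ with $\sigma\xi\in Z_{j+1}\setminus B_{j+1}$. Since $\sigma\partial\xi=0$ and $H_j(\Lm^t)$ is free, we have $\partial\xi=\sigma[z]$ for a cycle $z$ in $\Lm^t$. So we can represent $\xi$ by a chain $y$ with $\partial y=\sigma z$. Then $\sigma y$ is a cycle. It is non-zero in $H_{j+1}(\Lm)$, because $\sigma\xi\notin B$.

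Now take a homotopy equivalence $M\to S^3$, and translate each image loop on the left in the group $S^3$ so that it starts at the identity. This defines a $\tau$-equivariant map $\Lm\to\Om S^3$. It is an isomorphism in even homology, since $\Lm\simeq S^3\times\Om S^3$. Push $y$ and $z$ forward by this map. As $H_j(\Om S^3)=0$, we have $z=\partial y'$, and then $y+\sigma y'$ is a cycle. Since $\tau$ acts trivially on $H_{j+1}(\Om S^3)=\F_2$, we get $[\sigma y]=\sigma[y+\sigma y']=0$. This contradiction completes the proof of Lemma 4.3. \hb

{\bf Proof of Theorem 1.2.} Fix $J$, and let $b_*$ be the maximum of the integers $\min\{b(r),b_J\}$ over all regular values $r$. Choose an interval $I=(\alpha,\beta)$ of regular values on which $b\ge b_*$. By Lemma 4.1, $b\ge b_*$ at every point of $p^aI$, critical or not.

Suppose that $p^a\alpha\ge s_J$, and that $p^aI$ contains a $J$-free closed interval of length $W$. Then Lemma 4.3 gives a regular value $r$ with $b_*<b(r)\le b_J$. This contradicts the definition of $b_*$. \hb

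\subsection{Proof of Theorem 1.1}

{\bf Lemma 4.4.} {\it Let $(\lm_i)$ be a family of positive numbers such that $\nu(t)=\#\{i\mid\lm_i\le t\}$ is finite for all $t$, and let $p\ge2$ and $W>0$. Suppose that for every $J>0$ there is an interval $I=(\alpha,\beta)$, $0<\alpha<\beta<\infty$, such that for all large $a\in\N$, each closed subinterval of $p^aI$ of length $W$ contains a multiple of some $\lm_i>J$. Then}
$$\sum_i\frac1{\lm_i}=+\infty\qquad\mbox{\it and}\qquad\liminf_{t\to\infty}\frac{\nu(t)}{\log t}>0.$$

{\bf Proof.} Suppose that the sum converges. Then $\nu(t)=o(t)$, and we can choose $J$ with $\sum_{\lm_i>J}1/\lm_i<1/(4W)$. Let $T$ be the length of $p^aI$. This interval contains at least $T/(2W)-1$ disjoint closed intervals of length $W$. But it contains at most $T/(4W)+\nu(p^a\beta)$ multiples of the numbers $\lm_i>J$. For large $a$ this is a contradiction.

For the second assertion, write $\hat\chi(\xi)=\int\chi(r)e^{-\sqrt{-1}\xi r}dr$. Take a smooth, even, compactly supported function $\chi:\R\to[0,1]$ equal to $1$ on $[2,2+W]$. The function $\chi_0(r)=\max\{1-|r|,0\}^2$ satisfies
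$$\hat\chi_0(\xi)=\frac{4(\xi-\sin\xi)}{\xi^3}\ge\frac1{C(1+\xi^2)}.$$
So for a large constant $K$, the function $g=K\chi_0-\chi$ has $\hat g\ge0$. Fix $J$ such that $g$ is supported in $(-J/2,J/2)$, and take the corresponding interval $I$. For $\lm>J$ put
$$g_\lm(r)=1+\sum_{m\in\Z}g(r-m\lm).$$
This even periodic function takes values in $[0,K+1]$. Its Fourier coefficients are non-negative and summable, and its mean is at least $1$. It vanishes at $r$ whenever $[r+2,r+2+W]$ contains a multiple of $\lm$. For given $t$, form the Riesz product
$$\Pi(r)=\prod_{J<\lm_i\le t}g_{\lm_i}(r)=\sum_\xi\mu_\xi e^{\sqrt{-1}\xi r}.$$
Then $\mu_\xi\ge0$, $\mu_0\ge1$, and $\sum_\xi\mu_\xi=\Pi(0)\le(K+1)^{\nu(t)}$.

Fix a smooth even function $\psi$ of integral $1$ with compact support in $I\cup(-I)$. Let $a_1$ be the largest integer with $p^{a_1}\beta\le t$. By the hypothesis, there is $a_0$ independent of $t$ such that $\Pi(r)\psi(r/p^a)$ vanishes identically for $a_0\le a\le a_1$. Integration gives
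\begin{equation}\label{zero}
\sum_\xi\mu_\xi\hat\psi(p^a\xi)=0,\qquad a_0\le a\le a_1.
\end{equation}
Put $w(\xi)=1/(1+\xi^2)$ and $m_a=\sum_\xi\mu_\xi w(p^a\xi)$. The function $w-\hat\psi$ is $O(\xi^2)$ at $0$ and $O(\xi^{-2})$ at infinity. Hence there is $K'>1$ such that
$$|w(\xi)-\hat\psi(\xi)|\le K'\big(w(\xi)-w(p\xi)\big)\qquad\mbox{for all }\xi.$$
With (\ref{zero}), this gives $m_a\le K'(m_a-m_{a+1})$ for $a_0\le a\le a_1$. Therefore
$$1\le m_{a_1}\le(1-1/K')^{a_1-a_0}(K+1)^{\nu(t)}.$$
Since $a_1=\log t/\log p+O(1)$, the lemma follows. \hb

{\bf Proof of Theorem 1.1.} A prime closed geodesic of the universal cover projects to an iterate of a prime closed geodesic of $M$ which is not longer. At most $|\pi_1(M)|$ images lie over a given one. So we may assume that $M$ is simply connected and satisfies (FCG).

\medskip

{\bf Case 1:} {\it $H^*(M;\Q)$ is generated by one element.}

Then $F$ is reversible. By Theorem 1.2, Lemma 4.4 applies to the lengths $L(c)$, $c\in\Pp$. This gives (\ref{main}).

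\medskip

{\bf Case 2:} {\it $H^*(M;\Q)$ needs at least two generators.}

We use rational coefficients, and do not need reversibility. Let $\kappa$ be as in Lemma 2.2. Let $\Pp'$ be the set of prime closed geodesics, up to time shift, with $L(c)\le2\kappa\,\hat i(c)$.

Fix $J$. By Lemma 2.1 (iii), the iterates of the prime closed geodesics with $L(c)\le2\kappa J$ contribute a bounded total dimension to each degree greater than $3n$. By Lemmas 2.1--2.3, for every large $j$ there are therefore a degree $i\in[j,j+W_1]$, a prime closed geodesic $c$ and an integer $m\ge1$ with
$$L(c)>2\kappa J,\qquad mL(c)<\kappa i,\qquad |m\hat i(c)-i|\le3n.$$
For $j\ge6n$ we have $m\hat i(c)\ge i/2$. Hence $c\in\Pp'$ and $\hat i(c)>J$.

So the mean indices $\hat i(c)$, $c\in\Pp'$, satisfy the hypothesis of Lemma 4.4 with $p=2$, $I=(1,2)$ and $W=W_1+6n+1$. Since $L(c)\le2\kappa\,\hat i(c)$ on $\Pp'$, and each image carries at most two elements of $\Pp'$, we obtain (\ref{main}).

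This completes the proof of Theorem 1.1. \hb

\end{document}
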